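# Rigidity of rational homogeneous varieties in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth specialization of a Grassmannian is a Grassmannian, in every characteristic, including mixed characteristic. The same holds for all cominuscule varieties. More generally, we prove it for every rational homogeneous variety of Picard number one and type A, B, C, D or E, apart from one series, which contains the known counterexample.

**Contents.** 1. Introduction. 2. Models. 3. Linear spaces and quadrics. 4. Panels. 5. Simply laced varieties. 6. Lagrangian Grassmannians. 7. Isotropic Grassmannians. 8. Families. 9. Conclusions.

## 1. Introduction

A rational homogeneous variety has no small deformations (see Demazure [2]), but it can jump in the limit of a smooth family, as $\mathbb P^1\times\mathbb P^1$ jumps to a Hirzebruch surface.

**Theorem 1.** *Let $G$ be a simply connected simple Chevalley group scheme over $\mathbb Z$ of type A, B, C, D or E. Let $P$ be a maximal parabolic subgroup scheme, and $S=G/P$. Suppose that $S$ is not an orthogonal Grassmannian $\mathrm{OG}(n-1,2n+1)$ with $n\ge3$. Let $X\to\Sigma$ be a smooth proper morphism of schemes, with $\Sigma$ connected and locally noetherian. If one geometric fibre is isomorphic to $S$, then all are, and $X$ is isomorphic to $S\times\Sigma$ locally in the étale topology of $\Sigma$.*

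There is no condition on the characteristic. The theorem covers all cominuscule varieties, and every node of every simply laced diagram. Some exclusion is necessary: Pasquier & Perrin [13] found a smooth complex specialization of $\mathrm{OG}(2,7)$ which is not homogeneous. For simply laced groups we also treat singular special fibres, provided that no cycle class dies in the limit (Theorem 2).

Over $\mathbb C$, rigidity was proved by Hwang & Mok for Hermitian symmetric spaces [8]. It was then extended to the other varieties of Picard number one, apart from $\mathrm{OG}(2,7)$ (see [7, 9, 10]). Those proofs need every minimal rational curve through a general point to be free, and they integrate distributions. Neither step is available in characteristic $p$. Projective spaces and quadrics are rigid in every characteristic by the work of Fujita [4].

The closest earlier result is that of Gutt [6], who proved rigidity of cominuscule varieties in equal characteristic $p$ when $p$ exceeds an explicit bound. His bound depends on $S$ and on which power of the polarization is very ample on the special fibre. He asked whether it can be improved, whether there are counterexamples in small characteristic, and what happens beyond the cominuscule case. Theorem 1 removes the bound, shows that there are no cominuscule counterexamples, and settles most of the other cases.

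Our proof does not deform curves in the special fibre. We encode a degeneration by a nonarchimedean length function on the cone over $S$. That function gives an integral model to each of the rational curves in $G/B$ attached to simple roots. We show that these models are compatible in rank two, and that compatibility in rank two makes the degeneration trivial.

Two ideas have earlier sources. Hwang & Mok [8, §3] use cohomology classes to control limits of the two families of linear spaces in a Grassmannian. Occhetta, Solá Conde, Watanabe & Wiśniewski [12] recognize complex flag manifolds from their $\mathbb P^1$-fibrations. Our Proposition 1 is in that spirit, but it needs no fibration on the special fibre.

## 2. Models

### 2.1. Notation

Let $R$ be a complete discrete valuation ring with algebraically closed residue field $k$. Let $F$ be an algebraic closure of its fraction field, with absolute value $|\cdot|$ and valuation ring $\mathfrak o$. We freely replace $R$ by its integral closure in a finite extension, so that any finitely many objects over $F$ are defined over the fraction field of $R$.

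Norms on $F$-vector spaces are ultrametric. A *lattice norm* is one of the form $\|\sum x_ie_i\|=\max|x_i|$ in some basis. Its unit ball is a lattice, that is, the $\mathfrak o$-span of a basis. Subspaces, quotients, duals and exterior powers inherit lattice norms, and the infimum defining a quotient norm is attained. Each subspace has a reduction over $k$ of the same dimension. Two lattice norms on a plane give the same smooth $\mathfrak o$-model of its projective line exactly when they are proportional.

### 2.2. Gauges

Let $Z$ be a projective variety over $F$, embedded by sections of a line bundle $\mathcal O(1)$, and let $\hat Z$ be the set of $F$-points of its affine cone. On $S$, the bundle $\mathcal O(1)$ is always the ample generator of the Picard group.

**Definition 1.** A *polarized model* of $Z$ is an integral flat projective $R$-scheme $Y$, with an ample line bundle $L$ and an identification $(Y_F,L_F)=(Z,\mathcal O(1))$.

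A nonzero $v\in\hat Z$ gives a point $y\in Z(F)=Y(\mathfrak o)$, and $y^*L^{-1}$ is a lattice in the line $Fv$. Let $N(v)$ be the norm of $v$ for that lattice, and put $N(0)=0$. We call $N$ the *gauge* of the model.

This is the usual model metric on $L^{-1}$. It is unchanged by normalizing $Y$ or extending $R$.

**Lemma 1.** *Suppose that $Y$ is normal. A section $s$ of $L^r$ on the generic fibre extends to $Y$ if and only if $|s|\le N^r$ on $\hat Z$. Sections $s_i$ on $Y$ generate $L^r$ if and only if $\max|s_i|=N^r$. In particular, $N$ determines $Y$.*

*Proof.* By flatness, every closed point of $Y_k$ is the reduction of an $F$-point. If $s$ has a pole along a component of $Y_k$, then $|s|>N^r$ at any lift of a general point of that component. This gives the first claim. The second follows by evaluating at lifts of closed points. Finally, $Y=\operatorname{Proj}\bigoplus_r H^0(Y,L^r)$. ∎

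**Definition 2.** A gauge on $\hat S$ is *standard* if it is a constant multiple of a $G(F)$-translate of the gauge of $S_R$.

**Corollary 1.** *If a polarized model of $S_F$ has standard gauge, then after a finite extension of $R$ its normalization is isomorphic to $S_R$.*

### 2.3. Specialization

A polarized model $X$ of $S_F$ has a specialization map
$$\operatorname{sp}\colon CH_*(S_F)\to CH_*(X_k).$$
It takes a subvariety to the special fibre of its closure, and commutes with proper pushforward and with Chern classes of vector bundles on $X$. If $X$ is smooth, it is a ring homomorphism (Fulton [5, §20.3]). Recall that the Schubert classes form a basis of $CH_*(S_F)$, and that the intersection pairing is perfect.

**Lemma 2.** *Let $X$ be a smooth proper $R$-scheme with $X_F\cong S_F$. After a finite extension of $R$, it is a polarized model of $S_F$, and $\operatorname{sp}$ is injective.*

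*Proof.* The scheme $X$ is regular and $X_k$ is an irreducible principal divisor. So $\operatorname{Pic}X$ is generated by an extension $L$ of $\mathcal O(1)$. The complement of an affine neighbourhood of a point of $X_k$ is a nonempty horizontal divisor, hence the zero set of a section of a positive power of $L$. These neighbourhoods cover $X$, so $L$ is ample. Specialization preserves intersection numbers, so it is injective. ∎

### 2.4. Enlarging the field

A norm over $F$ need not be a lattice norm. We avoid this difficulty as follows.

Embed $F$ in an algebraically closed, spherically complete field $F'$ with value group $\mathbb R_{>0}$ (see Poonen [14]). Every norm on a finite dimensional $F'$-vector space has an orthogonal basis [1, §2.4.4], so is a lattice norm. Choose sections $s_i$ generating a power $L^r$. The formula $N^r=\max|s_i|$ extends $N$ to $F'$-points.

Robinson [15] proved that an extension of algebraically closed, nontrivially valued fields preserves the truth of first order statements. Lattice norms are parameterized by bases, and standard gauges by group elements and scalars. So the following are first order statements:

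- $N$ is induced by a lattice norm on each member of a given algebraic family of cones;
- $N$ is standard.

When proving an implication between statements of these kinds, we may therefore work over $F'$. We do so once in Section 6 and once in Section 7.

## 3. Linear spaces and quadrics

Fix a polarized model $(X,L)$ of $S_F$, with gauge $N$. We use two known theorems, both valid in every characteristic.

- *Fujita's inequality* [4]. If $L$ is ample on an integral projective variety $T$ of dimension $d$ over $k$, then $h^0(T,L)\le d+L^d$. If equality holds, then $L$ is globally generated.
- *The reduced fibre theorem* [16]. A flat $R$-scheme of finite type acquires a reduced special fibre after a finite extension of $R$ followed by normalization.

### 3.1. Low degree

**Lemma 3.** *Let $Z\subset S_F$ be a linear space, or a normal quadric hypersurface in its linear span. Then $N|_{\hat Z}$ is the restriction of a lattice norm on the span of $\hat Z$. After a finite extension of $R$, the normalization $Y$ of the closure of $Z$ in $X$ is the closure of $Z$ in the projective space of that lattice, and $Y_k$ is reduced.*

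*Proof.* Let $d\ge1$ be the dimension of $Z$ and $e\le2$ its degree. Extend $R$ so that $Y_k$ is reduced. It has pure dimension $d$ and degree $e$. The module $M=H^0(Y,L)$ is free of rank $d+e$, and $M_k=M\otimes k$ injects into $H^0(Y_k,L)$. If $Y_k$ is irreducible, then $M_k$ generates $L$ by Fujita's inequality.

Otherwise $e=2$ and $Y_k=Y_1\cup Y_2$, with both components of degree one. We claim that $Y_1\cap Y_2$ has dimension $d-1$. If not, then $d-1$ general sections of a high power of $L$ cut out a relative curve with no vertical components which misses $Y_1\cap Y_2$. Its generic fibre is connected and its special fibre is disconnected. This is impossible for a proper scheme over $R$.

The elements of $M_k$ which vanish on $Y_2$ restrict injectively to $Y_1$, and all vanish along a fixed prime divisor of its normalization. Since $Y_1$ has degree one, this is the whole zero divisor of each nonzero one, so they are proportional. The image of $M_k$ in $H^0(Y_2,L)$ therefore has dimension at least $d+1$. By Fujita's inequality it generates $L$ on $Y_2$. The same holds on $Y_1$.

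In all cases, $M$ defines a finite birational morphism from $Y$ onto the closure $\bar Z$ of $Z$ in $\mathbb P^{d+e-1}_R$. No nonzero linear form vanishes on the image of $Y_k$. So $\bar Z$ is either projective space, or a quadric with reduced special fibre and normal generic fibre. By Serre's criterion $\bar Z$ is normal, and hence $Y=\bar Z$. Apply Lemma 1. ∎

In particular, a smooth specialization of a projective space or of a quadric is a projective space or a quadric.

### 3.2. Rulings

**Lemma 4.** *Let $U$ and $W$ have dimension 2. Suppose that the ambient vector space of $\hat S$ has a subspace $A\oplus(U\otimes W)$ such that $\hat S$ contains all vectors $a+u\otimes w$. Suppose that the classes of $\mathbb P(A\oplus U\otimes w)$ and $\mathbb P(A\oplus u\otimes W)$ have different images under $\operatorname{sp}$. Then there are lattice norms on $U$ and $W$ with*
$$\min_{a\in A}N(a+u\otimes w)=\|u\|\,\|w\|.$$

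*Proof.* These vectors form the cone over a quadric $Z$ of rank 4, which is normal. Lemma 3 gives a lattice on $A\oplus(U\otimes W)$, and so a quotient lattice on $U\otimes W$. Let $Q$ be the closure of $\mathbb P(U)\times\mathbb P(W)$ in the projective space of the quotient lattice. Then $Y_k$ is the cone over $Q_k$ whose vertex is the reduction of $A$. In particular $Q_k$ is reduced.

Suppose that $Q_k$ is singular, so either a cone over a smooth conic or a pair of planes. Lift a smooth point $x\in Q_k$ to a point $[u\otimes w]$. The two rulings through $[u\otimes w]$ reduce to lines of $Q_k$ through $x$. In the first case these lines coincide, and in the second they lie in one plane. Either way, the cones over them are rationally equivalent in $Y_k$. Pushing forward to $X_k$ contradicts the hypothesis.

So $Q$ is a smooth quadric surface over the strictly henselian ring $\mathfrak o$. Hence it is $\mathbb P^1_{\mathfrak o}\times\mathbb P^1_{\mathfrak o}$ in its Segre embedding, and its gauge is a product. ∎

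## 4. Panels

In this section $F$ can be any algebraically closed nonarchimedean valued field.

### 4.1. Flatness

Fix a maximal torus and Borel subgroup $T\subset B\subset P$, with simple roots $\alpha_j$, simple reflections $s_j$ and longest element $w_0$. Let $o$ be the node defining $P$.

We use the language of buildings (see Tits [17]). A *chamber* is a point of $(G/B)(F)$. For a set $J$ of nodes, let $P_J\supset B$ be the parabolic subgroup whose Levi factor has simple roots $J$. A *residue of type $J$* is a fibre of $G/B\to G/P_J$, and its *rank* is $|J|$. A *$j$-panel* is a residue of type $\{j\}$, and is a projective line. The map $G/B\to S$ sends the $o$-panels isomorphically onto lines, and contracts the other panels.

The *standard models* of $(G/B)_F$ are the $G(F)$-translates of the model $(G/B)_{\mathfrak o}$. By taking closures, each one induces a model of every residue, which we also call standard. Since $G(F)=P_J(F)G(\mathfrak o)$, the standard models of a residue form one orbit under the $F$-points of its Levi group. Concretely:

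- the standard models of a panel are all its models isomorphic to $\mathbb P^1_{\mathfrak o}$;
- in type A, they are the flag schemes of lattices;
- in type B, they are the isotropic flag schemes of smooth quadrics over $\mathfrak o$;
- in type C, they are the isotropic flag schemes of self-dual symplectic lattices;
- for a product, they are the products of standard models.

**Definition 3.** A *system* is a choice of a standard model for each panel. It is *flat* if, for each residue of rank two, some standard model of that residue induces the chosen models on all of its panels.

We assume no continuity in these choices.

**Proposition 1.** *Every flat system is induced by a standard model of $G/B$.*

### 4.2. Galleries

Fix a flat system. Between opposite chambers $c,c'$ there is exactly one gallery for each reduced word of $w_0$. Call such a gallery *good* if any two consecutive chambers have different reductions in the model of their common panel.

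**Lemma 5.** *If one of these galleries from $c$ to $c'$ is good, then all are.*

*Proof.* Any two reduced words are related by braid moves. A braid move changes one segment of the gallery, lying in a residue of rank two, and fixes its ends. Reduce this segment in a standard model of the residue which induces the system. Its type is a reduced word for the longest element of the dihedral group. So its consecutive chambers have different reductions if and only if its ends have opposite reductions. This condition depends only on the ends. ∎

We then call $(c,c')$ a *good pair*. This relation is symmetric. Good pairs exist, because we can build a good gallery one step at a time.

Define $j^*$ by $\alpha_{j^*}=-w_0\alpha_j$. For opposite $c,c'$, let $\Pi$ be the $j$-panel of $c$ and $\Pi'$ the $j^*$-panel of $c'$. The *projection* $\pi\colon\Pi\to\Pi'$ takes each chamber to the unique chamber of $\Pi'$ not opposite to it.

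**Lemma 6.** *If $(c,c')$ is good, then $\pi$ extends to an isomorphism between the models of $\Pi$ and $\Pi'$.*

*Proof.* We first recall a factorization in the Weyl group (compare Deodhar [3]). Suppose that $w\ne1$ and that $w\alpha_l$ is simple. Choose $i$ with $w\alpha_i<0$. Write $w=w'u$, with $u\in\langle s_i,s_l\rangle$ and $w'$ minimal in its coset. Then $u\neq1$, the lengths add, and $w'\alpha_i,w'\alpha_l$ are positive. Since $w'(u\alpha_l)$ is simple, $u\alpha_l$ must be $\alpha_i$ or $\alpha_l$.

Apply this repeatedly to $w=w_0s_{j^*}$, which takes $\alpha_{j^*}$ to $\alpha_j$. We get $w=u_1\cdots u_r$, with lengths adding, and nodes $j=l_0,\dots,l_r=j^*$ with $u_t\alpha_{l_t}=\alpha_{l_{t-1}}$. Each $u_t$ lies in the Weyl group of a pair of nodes $J_t$ containing $l_{t-1}$ and $l_t$.

By Lemma 5 there is a good gallery through chambers $c=d_0,d_1,\dots,d_r,c'$, where $(d_{t-1},d_t)$ has relative position $u_t$. Their reductions, in the model of their $J_t$-residue, also have relative position $u_t$. So we can identify that model with $(P_{J_t}/B)_{\mathfrak o}$ in such a way that $d_{t-1}=B$ and $d_t=u_tB$.

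Let $g$ run through the root subgroup $\mathrm{SL}_2$ of $\alpha_{l_{t-1}}$. The map $gB\mapsto gu_tB$ is an isomorphism over $\mathfrak o$ from the $l_{t-1}$-panel of $d_{t-1}$ to the $l_t$-panel of $d_t$. It takes each chamber to one in relative position $u_t$. The composite of these maps takes each chamber of $\Pi$ to a chamber of $\Pi'$ in relative position $w\ne w_0$. So the composite is $\pi$. ∎

### 4.3. Development

The following argument is modelled on the proof of Tits's rigidity theorem [17, 4.1.1].

*Proof of Proposition 1.* Choose a good pair. After translating, it is $(B,w_0B)$. In each panel through $B$, the two $T$-fixed chambers $B$ and $s_jB$ have different reductions, by Lemma 5. The group $F^\times$ acts transitively on the standard models of $\mathbb P^1$ in which $0$ and $\infty$ have different reductions. The simple roots map $T(F)$ onto $\prod_jF^\times$. Hence some $T(F)$-translate of $(G/B)_{\mathfrak o}$ induces the given models on all panels through $B$. It defines a second flat system, for which $(B,w_0B)$ is also good.

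Call a chamber *matched* if the two systems agree on all panels through it. Call a pair *matched* if it is good for both systems and one of its chambers is matched. By Lemma 6, both of its chambers are then matched. We have one matched pair, and any two chambers are joined by a gallery. So it suffices to prove that if $(c,c')$ is matched, then every chamber $d$ adjacent to $c$ belongs to a matched pair.

Let $\Pi$ be the panel containing $c$ and $d$, with projection $\pi\colon\Pi\to\Pi'$. The two systems agree on $\Pi$ and on $\Pi'$. Choose $c''\in\Pi'$ whose reduction differs from those of $\pi(c)$ and $\pi(d)$.

Take a good gallery from $c$ to $c'$ whose last step is from $\pi(c)$ to $c'$. Replacing $c'$ by $c''$ shows that $(c,c'')$ is good for both systems. So this pair is matched.

Now take a good gallery from $c$ to $c''$ whose first step is from $c$ to $\pi^{-1}(c'')$. By Lemma 6, the chambers $d$ and $\pi^{-1}(c'')$ have different reductions. Replacing $c$ by $d$ shows that $(d,c'')$ is good for both systems. Since $c''$ is matched, this pair is matched. ∎

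By Lemma 3, the gauge of a polarized model gives a model of each line of $S$, and so of each $o$-panel.

**Corollary 2.** *If these models of the $o$-panels belong to a flat system, then the gauge $N$ is standard.*

*Proof.* By Proposition 1, some standard gauge $N_0$ gives the same model to each $o$-panel. The function $N/N_0$ on $S(F)$, pulled back to chambers, is therefore constant on each $o$-panel. It is constant on the other panels because they are contracted. So it is constant. ∎

## 5. Simply laced varieties

**Theorem 2.** *Suppose that $G$ has type A, D or E. Let $X$ be a polarized model of $S_F$, possibly singular, for which $\operatorname{sp}$ is injective. After a finite extension of $R$, the normalization of $X$ is isomorphic to $S_R$.*

*Proof.* We construct a flat system. Embed $S$ by all sections of $\mathcal O(1)$, and let $e_0\in\hat S$ be a highest weight vector, of weight $\omega$.

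*The system.* For a node $j$, let $o=j_1,\dots,j_d=j$ be the path from $o$ to $j$ in the Dynkin diagram. Let $e_r$ be an extremal vector of weight
$$s_{j_r}\cdots s_{j_1}\omega=\omega-\alpha_{j_1}-\dots-\alpha_{j_r},$$
and put $\Lambda_j=\langle e_0,\dots,e_d\rangle$. The subgroup $\mathrm{SL}_{d+1}$ of the path acts on $\Lambda_j$ by its standard representation. So $\mathbb P(\Lambda_j)$ lies in $S$, and is the Schubert variety of $s_{j_d}\cdots s_{j_1}$.

The residue of type $\{j_1,\dots,j_d\}$ through a chamber $gB$ is the variety of complete flags in $g\Lambda_j$. By Lemma 3, $N$ is a lattice norm on $g\Lambda_j$. This gives a standard model of the residue, and we give its $j$-panels the induced models. Explicitly, the $j$-panel through $gB$ is
$$\mathbb P\bigl(g\Lambda_j/g\langle e_0,\dots,e_{d-2}\rangle\bigr),$$
with the quotient norm. For $j=o$ this is the model given by $N$.

*Flatness on a path.* Suppose that $l$ lies on the path to $j$. The standard model just constructed also induces the chosen models on its $l$-panels, since all the norms are restrictions of $N$. So the system is flat on residues of type $\{j,l\}$.

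*Flatness at a fork.* Suppose that neither of $j,l$ lies on the path to the other. After translating, it suffices to consider the residue through $B$. Let $j_r$ be the last common node of the two paths, and let $j'$ and $l'$ be the next nodes on them. The two branches, from $j'$ to $j$ and from $l'$ to $l$, give a subgroup $\mathrm{SL}(U)\times\mathrm{SL}(W)$.

This subgroup fixes $A=\langle e_0,\dots,e_{r-1}\rangle$ pointwise, because these extremal weights are orthogonal to its roots. The weight of $e_r$ pairs to $1$ with the coroots of $j'$ and $l'$, and to $0$ with the other simple coroots of the branches. So $e_r$ generates the module $U\otimes W$, say with $e_r=u_1\otimes w_1$. It follows that $\hat S$ contains all vectors $a+u\otimes w$, and that
$$\Lambda_j=A\oplus U\otimes w_1,\qquad \Lambda_l=A\oplus u_1\otimes W.$$

Put $\nu(u,w)=\min_{a\in A}N(a+u\otimes w)$. For 2-dimensional subspaces $U'\subset U$ and $W'\subset W$, the spaces $A\oplus U'\otimes w$ and $A\oplus u\otimes W'$ are translates of $\Lambda_{j'}$ and $\Lambda_{l'}$. They represent different Schubert classes, so Lemma 4 applies. Thus for nonzero $w,w'$, the norms $\nu(\cdot,w)$ and $\nu(\cdot,w')$ are proportional on every plane in $U$, and hence on $U$. The same holds with $U$ and $W$ interchanged.

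The residue of the two branches is the product of the flag varieties of $U$ and $W$. At a chamber whose flags begin with $Fu$ and $Fw$, the model of the $j$-panel is induced by the norm $\nu(\cdot,w)$. The model of the $l$-panel is induced by $\nu(u,\cdot)$. Up to scale, these norms do not depend on the chamber. So one product model induces them all.

The system is flat. Apply Corollaries 2 and 1. ∎

**Example.** The degeneration of $\mathrm{Gr}(2,4)$ to a quadric cone is a nontrivial normal polarized model. The two families of planes have the same class in the limit, so the hypothesis on $\operatorname{sp}$ cannot be dropped.

## 6. Lagrangian Grassmannians

**Proposition 2.** *Let $S=\mathrm{LG}(n,2n)$, with $n\ge3$. The gauge of every smooth polarized model $X$ of $S_F$ is standard.*

*Proof.* For an isotropic subspace $C$ of dimension $n-2$, the Lagrangian subspaces containing $C$ form a smooth quadric threefold $S_C$. By Lemma 3, its normalized closure $Y$ is a quadric over $R$.

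If $Y_k$ were singular, it would contain a plane, and so $X_k$ would carry a 2-cycle of degree one. But Chevalley's formula gives $\sigma_1^2=2\sigma_2$ in the Chow ring of $S$, where $\sigma_1=c_1(\mathcal O(1))$. After specialization, this shows that every 2-cycle on $X_k$ has even degree. So $Y$ is smooth.

Since $\mathrm{Spin}_5=\mathrm{Sp}_4$, there is therefore a self-dual lattice norm on $C^\perp/C$ which induces $N$ on $\hat S_C$, up to a constant. It remains to show that this property, for all $C$, makes $N$ standard. By §2.4 we may work over $F'$.

For isotropic $A$ of dimension $n-1$, the Lagrangian subspaces containing $A$ form the line $\mathbb P(A^\perp/A)$. Give $A^\perp/A$ the unique self-dual lattice norm proportional to $N$. For any hyperplane $C\subset A$, this is the subquotient norm from $C^\perp/C$, since the latter is also self-dual and proportional to $N$.

Let $\Lambda$ be Lagrangian, and let $\varphi\in\Lambda^*$ be nonzero, with kernel $A$. Define $\|\varphi\|$ to be the norm of $\varphi$ as a functional on the line $\Lambda/A\subset A^\perp/A$. Every plane in $\Lambda^*$ has the form $(\Lambda/C)^*$. On it, $\|\cdot\|$ is dual to the norm of $\Lambda/C\subset C^\perp/C$. So $\|\cdot\|$ satisfies the ultrametric inequality, and is a lattice norm on $\Lambda^*$.

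A chamber is an isotropic flag $A_1\subset\dots\subset A_n=\Lambda$. Give the $i$-panels, for $i<n$, the models induced by the norm on $\Lambda^*$. Give the $n$-panels the models induced by $N$. This system is flat on residues of type $\{i,l\}$ with $i,l<n$ by construction. On residues of type $\{n-1,n\}$ it is induced by the lattice in $A_{n-2}^\perp/A_{n-2}$.

Finally, consider a residue of type $\{i,n\}$, with $i\le n-2$. Here $A=A_{n-1}$ is fixed, and so is the model of $\mathbb P(A^\perp/A)$. The model of an $i$-panel depends only on the quotient norm on $A^*$. If $\psi\in A^*$ is nonzero with kernel $C$, then all its extensions to $\Lambda$ lie in $(\Lambda/C)^*$. So its quotient norm is its norm as a functional on $A/C\subset C^\perp/C$, which does not depend on $\Lambda$. The system is flat, and Corollary 2 applies. ∎

## 7. Isotropic Grassmannians

Let $S$ be the variety of isotropic $m$-planes in a space $V$, in one of the following two cases:

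- $V$ is symplectic of dimension $2n$, and $2\le m\le n-1$;
- $V$ has dimension $2n+1$ and a quadratic form $q$ defining a smooth quadric, and $2\le m\le n-2$.

In the second case, *isotropic* means that $q$ vanishes identically, and $\perp$ refers to the polar form $b$. In the first case every vector is isotropic. Put $j=n-m$. We use the Plücker embedding. Let $X$ be a smooth polarized model, with gauge $N$.

For isotropic $A$ of dimension $m-1$, let $S_A\subset S$ consist of the planes containing $A$. It is $\mathbb P(A^\perp/A)$ in the symplectic case, and a smooth quadric of dimension $2j+1$ in the orthogonal case.

### 7.1. A norm on $V$

**Lemma 7.** *There is a lattice norm on $V$ whose $m$-th exterior power restricts to $N$.*

*Proof.* We use only the conclusions of Lemmas 3 and 4 for the families of cones named below. By §2.4 we may therefore work over $F'$.

*Step 1: lengths of isotropic vectors.* Let $\Lambda$ be isotropic of dimension $m+1$. By Lemma 3, $N$ is a lattice norm on $\bigwedge^m\Lambda$. So it is the exterior power of a unique lattice norm on $\Lambda$.

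We claim that the induced norm on a hyperplane $E\subset\Lambda$ depends only on $E$. For $u\in\bigwedge^{m-1}E$ and isotropic $w\in E^\perp/E$, put
$$\nu(u,w)=\min_{a\in\det E}N(a+u\wedge w).$$
If $\Lambda=E+F'w$, then $\nu(\cdot,w)$ is proportional to the induced norm on $\bigwedge^{m-1}E$. It therefore determines the norm on $E$ up to scale, and $N|_{\det E}$ fixes the scale.

Take a plane $U\subset\bigwedge^{m-1}E$, and a plane $W\subset E^\perp/E$ consisting of isotropic vectors. Consider the two projective planes $\mathbb P(\det E\oplus U\wedge w)$ and $\mathbb P(\det E\oplus u\wedge W)$. The second Chern class of the tautological bundle has degree $1$ on the first and $0$ on the second. By Lemmas 2 and 4, the norms $\nu(\cdot,w)$ are proportional as $w$ varies in $W$. Any two isotropic vectors of $E^\perp/E$ are joined by a chain of such planes $W$; in the orthogonal case this uses $j\ge2$. This proves the claim.

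For an isotropic vector $v\neq0$, define $\|v\|$ using any isotropic $m$-plane containing it. Any two such planes are joined by a chain of such planes in which consecutive members lie in a common $\Lambda$, because the building of $v^\perp/v$ is connected. So $\|v\|$ is well defined.

For isotropic $A$ of dimension $m-1$, the gauge on $\hat S_A$ is proportional to $\operatorname{dist}(v,A)=\min_{a\in A}\|v+a\|$. By Lemma 3, this function of isotropic vectors extends to a norm on $A^\perp/A$.

*Step 2: short sums.* Suppose that $u=u_1+\dots+u_r$, with all these vectors isotropic. Assume $r\le2$ in the symplectic case and $r\le4$ in the orthogonal case. We claim that
$$\|u\|\le\max\|u_i\|.\tag{1}$$

The common orthogonal of the $u_i$ has dimension at least $2n-2$, respectively $2n-3$. It therefore contains an isotropic $m$-plane $E$. The space $E+F'u$ is isotropic, so carries a lattice norm. For $u\ne0$, choose a hyperplane $A\subset E$ whose reduction does not contain the reduction of the line $F'u$. Then
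$$\|u\|=\operatorname{dist}(u,A)\le\max\operatorname{dist}(u_i,A)\le\max\|u_i\|.$$
This finishes the symplectic case.

*Step 3: long sums.* In the orthogonal case, we prove (1) for $r\ge5$ by induction. Number the vectors so that $|b(u_1,u_2)|\le|b(u_3,u_4)|$. The polynomial
$$q\bigl(u_1+u_2+\lambda(u_3+u_4)\bigr)$$
has constant term $b(u_1,u_2)$ and quadratic coefficient $b(u_3,u_4)$. So it has a root with $|\lambda|\le1$. For this root, $w=u_1+u_2+\lambda u_3+\lambda u_4$ is isotropic, and $\|w\|\le\max\|u_i\|$ by Step 2. Now
$$u=w+(1-\lambda)u_3+(1-\lambda)u_4+u_5+\dots+u_r$$
is a sum of $r-1$ terms, which completes the induction.

For $v\in V$, let $\rho(v)$ be the infimum of $\max\|u_i\|$ over all expressions of $v$ as a sum of isotropic vectors. This is a seminorm, and it extends $\|\cdot\|$ by (1). Its kernel contains no nonzero isotropic vector, so has dimension at most one. If the kernel is zero, we are done.

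Otherwise write $V=F'z\oplus V'$, where $z$ spans the kernel, and let $x$ be the coordinate along $z$. The equation $q=0$ is, up to a constant, monic and quadratic in $x$. So $|x|\le c\rho$ on isotropic vectors, for some constant $c>0$. The norm $\max(\rho,|x|/c)$ then extends $\|\cdot\|$. ∎

### 7.2. Nondegeneracy

We return to $F$. Let $M\subset V$ be the lattice given by Lemma 7, and extend $R$ so that $M$ is defined over it. By Lemma 1, the Plücker coordinates generate $L$. They define a finite morphism $X\to\mathrm{Gr}(m,M)$. Let $\mathcal E$ be the pullback of the tautological bundle, and put $h=c_1(L)$.

**Lemma 8.** *For each isotropic $A$ of dimension $m-1$, the following holds. In the orthogonal case, the normalized closure of $S_A$ is a smooth quadric. In the symplectic case, the subquotient norm on $A^\perp/A$ is proportional to a self-dual norm.*

*Proof.* Consider the orthogonal case. On the generic fibre, the component of $c(\mathcal E)^{-1}$ of degree $j+1$ is the pushforward from $\mathbb P(\mathcal E)$ of the $n$-th power of the hyperplane class of the quadric $\{q=0\}$. On that quadric, the $n$-th power is twice the class of a linear space. So this component is divisible by 2, and it remains so on $X_k$.

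Let $Y$ be the normalized closure of $S_A$, which is a quadric by Lemma 3. On $Y$, the bundle $\mathcal E$ has a trivial subbundle of rank $m-1$, so $c(\mathcal E)=1-h$. If $Y_k$ were singular, it would contain a linear space $\mathbb P^{j+1}$. On that space our class would have degree $1$, a contradiction.

Consider the symplectic case. On the generic fibre $\mathcal E^\perp/\mathcal E$ has rank $2j$, so the component of $\bigl(c(\mathcal E)c(\mathcal E^*)\bigr)^{-1}$ of degree $2j+2$ vanishes. It therefore vanishes on $X_k$.

Choose a hyperplane $C\subset A$, and let $M'$ be the induced lattice in $C^\perp/C$, of rank $2j+4$. Scale the symplectic form to be primitive on $M'$. The hyperplane section of $\mathrm{Gr}(2,M')$ which it defines is flat, and its generic fibre lies in $S$. So it lies in the image of $X$.

Suppose that the reduction of the form has a nonzero kernel vector. The planes containing that vector form a $\mathbb P^{2j+2}$ in the image of $X_k$. On a subvariety of $X_k$ mapping finitely onto it, we have $c(\mathcal E)=1-h$. Our class there is $h^{2j+2}$, which has positive degree. This is a contradiction. So $M'$ is self-dual up to scale, and the same follows for its subquotient in $A^\perp/A$. ∎

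### 7.3. Flatness

**Proposition 3.** *The gauge $N$ is standard.*

*Proof.* A chamber is an isotropic flag $A_1\subset\dots\subset A_n$. Its residue of type $\{1,\dots,m\}$ is the flag variety of $A_{m+1}$, and the norm gives it a standard model. Its residue of type $\{m,\dots,n\}$ is the isotropic flag variety of $A_{m-1}^\perp/A_{m-1}$, and Lemma 8 gives it a standard model. On the $m$-panels, both induce the model given by $N$. So they define a system.

It remains to check flatness on residues of type $\{i,l\}$, with $i<m<l$. On such a residue $A_m$ is fixed. The $i$-panels get their models from the norm on $A_m$. The $l$-panels get theirs from the induced model of $\mathbb P(A_m^\perp/A_m)$, or of its quadric in the orthogonal case. The gauge of that model is proportional to $\operatorname{dist}(\cdot,A_m)$, so by Lemma 1 it does not depend on $A_{m-1}$. Hence a product model induces the system on this residue. Apply Corollary 2. ∎

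## 8. Families

**Theorem 3.** *Let $S$ be as in Theorem 1, and let $X$ be a smooth proper $R$-scheme with $X_F\cong S_F$. After a finite extension of $R$, we have $X\cong S_R$.*

*Proof.* By Lemma 2, $X$ is a normal polarized model and $\operatorname{sp}$ is injective. Theorem 2 covers types A, D and E.

In type $B_n$, node $1$ gives a quadric, covered by Lemma 3. Node $n$ gives the spinor variety of $D_{n+1}$. Nodes $2,\dots,n-2$ are covered by Proposition 3 and Corollary 1.

In type $C_n$ with $n\ge3$, node $1$ gives a projective space. The other nodes are covered by Propositions 2 and 3 and Corollary 1. ∎

*Proof of Theorem 1.* Demazure [2] proved that $H^1(S,T_S)=0$ over every field. Consequently, a smooth proper family is trivial on an étale neighbourhood of any point whose geometric fibre is $S$. So the set $\Sigma'$ of these points is open.

Every specialization of points of $\Sigma$ is realized by a morphism from the spectrum of a discrete valuation ring. We may take this ring to be complete, with algebraically closed residue field. By Theorem 3, $\Sigma'$ is stable under specialization. Since $\Sigma$ is locally noetherian, $\Sigma'$ is closed, and so equals $\Sigma$. ∎

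Javanpeykar & Loughran [11] say that a twisted flag variety has good reduction if it has a *flag scheme* as a model, that is, a smooth proper model whose geometric fibres are all flag varieties. For forms of our varieties $S$, Theorem 1 shows that every smooth proper model is a flag scheme. They prove that a dense open subscheme of the spectrum of a ring of algebraic integers carries only finitely many flag schemes of each dimension. Hence:

**Corollary 3.** *Let $S$ be as in Theorem 1, and let $\Sigma$ be a dense open subscheme of $\operatorname{Spec}\mathcal O_K$, for a number field $K$. Up to isomorphism, there are only finitely many smooth proper $\Sigma$-schemes with geometric generic fibre $S$.*

## 9. Conclusions

Proposition 1 holds for every Dynkin type. It reduces rigidity to constructing models of the panels and checking them in rank two.

We have not done this for $\mathrm{OG}(n-1,2n+1)$, for the four varieties of $F_4$, or for the adjoint variety of $G_2$. In the first series, the residue of type $\{n-2,n\}$ is the product of a line and a conic. Lemma 4 does not apply to it, and the example of Pasquier & Perrin shows that no replacement can hold for $n=3$. The other omitted varieties are rigid in characteristic zero. We do not know whether they are rigid in every characteristic.

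Ampleness of $L$ enters in Lemma 3, where it prevents linear spaces from breaking. It is automatic for smooth proper families of schemes, but our argument does not give it for algebraic spaces or for complex analytic families. So we make no claim about non-Kähler limits.
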